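\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Corr}{\operatorname{Corr}}
\newcommand{\Bl}{\operatorname{Bl}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{defi}[lem]{Definition}

\title{Twisted correspondences and the derived invariance of the Libgober-Wood number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Two smooth complex projective varieties are called derived equivalent if
their bounded derived categories of coherent sheaves are equivalent as
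$\C$-linear triangulated categories. Such varieties have the same dimension,
but they need not be birational. Homological mirror symmetry \cite{K} leads
to the conjecture that they have the same Hodge numbers. This would also
follow from Orlov's conjecture that their rational Chow motives are
isomorphic \cite{O2}. The difficulty is that the isomorphism induced on
cohomology by an equivalence preserves the difference $p-q$ of the two Hodge
degrees, but in general preserves neither $p$ nor $p+q$.

The conjecture holds when the canonical bundle or its inverse is ample, since
the two varieties are then isomorphic \cite{BO}. Popa and Schnell \cite{PS}
proved that $h^{1,0}$ is a derived invariant and deduced the conjecture in
dimension three. Abuaf \cite{A} proved that derived equivalent fourfolds have
the same numbers $h^{0,q}$, and that they have the same Hodge numbers if they
have the same $h^{1,1}$. In positive characteristic the analogous statement
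is false \cite{AB}.

Some combinations of Hodge numbers are Chern numbers. The first one is the
Euler characteristic, which is a derived invariant because the parity of
$p+q$ is preserved. The next one was found by Libgober and Wood \cite{LW}.
For a variety $X$ of dimension $n$, their formula reads
\begin{equation} \label{eqn:LW}
 \sum_{p,q} (-1)^{p+q} \left(p-\frac{n}{2}\right)^{2} h^{p,q}(X)
 = \frac{n}{12} \int_{X} c_{n}(X) + \frac{1}{6} \int_{X} c_{1}(X)\, c_{n-1}(X).
\end{equation}
The same identity governs the constant term of the Virasoro operator $L_{0}$
in Gromov-Witten theory (cf.\ \cite{EHX} \cite{B}). The conjecture therefore
predicts that the {\it Libgober-Wood number} $\int_{X} c_{1}c_{n-1}$ is a
derived invariant. This number cannot be read off from Hochschild homology.
For example, $\PP^{1} \times \PP^{1} \times \PP^{2}$ and a smooth
intersection of two quadrics in $\PP^{6}$ both have $12$-dimensional
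cohomology consisting of classes of type $(p,p)$, while their Libgober-Wood
numbers are $60$ and $36$. The prediction is known for $n \leq 3$ by
\cite{PS}, and for $n=4$ it can be extracted from \cite{A} and the invariance
of the signature. We are not aware of an earlier proof in arbitrary
dimension.

In this paper we will prove that the Libgober-Wood number is a derived
invariant of smooth complex projective varieties in every dimension (see
Theorem~\ref{thm:main}). No assumption is made on the canonical bundle or on
the equivalence. More generally, $\int c_{1}(L)\, c_{n-1}$ is preserved
whenever an equivalence intertwines the tensor products with two line bundles
(see Theorem~\ref{thm:L}). It follows that the combination
$\sum_{i} (-1)^{i}\, i^{2}\, b_{i}$ of Betti numbers is a derived invariant,
and so is $\sum_{p,q} (-1)^{p+q} f(p,q)\, h^{p,q}$ for every polynomial $f$
of degree at most three (see Corollary~\ref{cor:moments}). As an application,
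we obtain the invariance of all Hodge numbers for varieties of dimension at
most six whose cohomology consists of classes of type $(p,p)$ (see
Corollary~\ref{cor:six}). We do not prove the conjecture on Hodge numbers in
general. In particular, Theorem~\ref{thm:main} gives no new information when
the canonical class is numerically trivial.

The proof uses all powers of the line bundle at the same time. Let $\mu$ be
the operator which acts by $p$ on $H^{q}(X, \Omega^{p} \otimes L^{m})$. Its
supertrace is a linear function of $m$ with slope $-\int_{X} c_{1}(L) c_{n-1}$.
An equivalence does not commute with $\mu$. However, the commutator is given
by an algebraic cycle together with an isomorphism of the two line bundles
along this cycle. We call such an object a twisted correspondence. A Lefschetz
formula shows that the supertrace of a twisted correspondence is a linear
combination of exponential functions of $m$ with constant coefficients (see
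Theorem~\ref{thm:trace}). A non-constant linear function is not of this form,
so the two slopes must agree.

Some of the ingredients have well known precedents. Hochschild homology with
coefficients in powers of the canonical bundle was shown to be a derived
invariant by Orlov \cite{O1} (see also \cite{L}). The untwisted action of
correspondences with supports on Hodge cohomology was developed in \cite{CR}.
The lifting of kernels in Lemma~\ref{lem:lift} is a multiplicative form of
the spectral construction of \cite{BNR}.

In Section~\ref{sec:Hodge}, we prove an intersection formula for Hodge
cohomology with coefficients in a line bundle. In Section~\ref{sec:Corr}, we
define twisted correspondences and compute their supertraces.
Section~\ref{sec:FM} constructs twisted correspondences from Fourier-Mukai
kernels. The results on Chern numbers and Hodge numbers are deduced in
Section~\ref{sec:App}.

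\section{Hodge cohomology with coefficients in a line bundle}
\label{sec:Hodge}

All varieties are irreducible and defined over $\C$. Chow groups $A_{k}(Z)$
have rational coefficients, and we use refined Gysin maps as in
\cite[Chapter 6]{F}. For a smooth projective variety $X$ of dimension
$n \geq 1$ and a line bundle $L$ on $X$, let
\[ H(X,L) := \bigoplus_{p,q} H^{q}(X, \Omega^{p}_{X} \otimes L). \]
We represent elements of this space by $\bar{\partial}$-closed forms with
values in $L$. The parity $|a|$ of a class $a$ of type $(p,q)$ is $p+q$
modulo $2$, and $\str$ denotes the supertrace with respect to this parity. By
Serre duality, $(a,b) \mapsto \int_{X} a \wedge b$ is a perfect pairing
between $H(X,L)$ and $H(X,L^{-1})$. The {\it grading operator} $\mu_{X}$
multiplies a class of type $(p,q)$ by $p$.

\begin{lem} \label{lem:mu}
For every integer $m$,
\[ \str\left( \mu_{X} \mid H(X,L^{m}) \right)
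  = \frac{n}{2} \int_{X} c_{n}(X) - m \int_{X} c_{1}(L)\, c_{n-1}(X). \]
\end{lem}
{\bf Proof}:
Let $x_{1}, \ldots, x_{n}$ be the Chern roots of $X$. Then
\[ \sum_{p} (-y)^{p} \ch(\Omega^{p}_{X}) \td(X)
  = \prod_{i=1}^{n} \left( x_{i} + (1-y) \frac{x_{i}}{e^{x_{i}}-1} \right). \]
The derivative of the right hand side at $y=1$ is
$-c_{n-1}(X) + \frac{n}{2} c_{n}(X)$. Multiply by $e^{m c_{1}(L)}$ and apply
the Hirzebruch-Riemann-Roch theorem.
$\Box$

\medskip
We will integrate such classes over cycles along which the line bundle has a
section. Let $f: Z \rightarrow W$ be a morphism from a projective scheme to a
smooth projective variety. Let $N$ be a line bundle on $W$, $e$ a section of
$f^{*}N$, and $\eta \in H(W,N^{-1})$. For any morphism $V \rightarrow Z$ from
a smooth projective variety, the product of the pull-backs of $e$ and $\eta$
is an element
\[ e\eta \in H(V, \cO_{V}) = H^{*}(V; \C), \]
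and these elements are compatible with further pull-backs. We define the
integral of $e\eta$ over a subvariety of $Z$ to be its integral over a
resolution of this subvariety. By linearity we obtain $\int_{\alpha} e\eta$
for every cycle $\alpha$ on $Z$. If $\alpha$ is the push-forward of a cycle
on $V$, this number is the value of the ordinary cohomology class $e\eta$ on
that cycle. A principal divisor on a subvariety of $Z$ is the push-forward of
a principal divisor on a resolution, which is homologous to zero. Hence
$\int_{\alpha} e\eta$ depends only on the class of $\alpha$ in $A_{*}(Z)$. It
is also compatible with push-forward of cycles.

\begin{defi}
{\rm Let $S$ be a smooth closed subscheme of pure codimension $c$ in a smooth
projective variety $T$. Let $N$ be a line bundle on $T$ and $e$ a section of
$N|_{S}$. Define $[S,e] \in H^{c}(T, \Omega^{c}_{T} \otimes N)$ by}
\[ \int_{T} [S,e] \wedge \eta = \int_{S} e\eta
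   \hspace{20pt} \mbox{\rm for all } \eta \in H(T,N^{-1}). \]
\end{defi}

By Cauchy's formula, $[S,e]$ is the image of the element of
\[ H^{c}_{S}(T, \Omega^{c}_{T} \otimes N)
   = H^{0}\left(T, {\cal H}^{c}_{S}(\Omega^{c}_{T} \otimes N)\right) \]
which is given locally, up to a constant depending only on $c$, by
\[ \tilde{e} \; \frac{dz_{1} \wedge \cdots \wedge dz_{c}}{z_{1} \cdots z_{c}} \]
(cf.\ \cite[Chapter 5]{GH}). Here $z_{1}, \ldots, z_{c}$ are local equations
of $S$ and $\tilde{e}$ is any local extension of $e$. This description shows
that
\begin{equation} \label{eqn:transversal}
 g^{*}[S,e] = [g^{-1}(S), \, g^{*}e]
\end{equation}
for every morphism $g$ of smooth projective varieties which is transversal to
$S$. In particular $g^{*}[S,e] = 0$ if the image of $g$ does not meet $S$.

We need a similar formula without transversality. Note that $e$ need not
extend even to the first infinitesimal neighborhood of $S$.

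\begin{lem} \label{lem:Gysin}
Let $i: S \rightarrow T$ be the inclusion, and let $g: W \rightarrow T$ be
any morphism from a smooth projective variety. Then for all
$\eta \in H(W, g^{*}N^{-1})$,
\[ \int_{W} g^{*}[S,e] \wedge \eta = \int_{i^{!}[W]} e\eta, \]
where $i^{!}[W] \in A_{\dim W - c}(g^{-1}(S))$ is the refined intersection
class.
\end{lem}
{\bf Proof}:
We use deformation to the normal cone (cf.\ \cite[Section 5.1]{F}). Let
$Z = g^{-1}(S)$ be the scheme-theoretic inverse image and $C$ its normal cone
in $W$. Let
\[ \widetilde{T} = \Bl_{S \times \{0\}} (T \times \PP^{1}), \hspace{30pt}
   \widetilde{W} = \Bl_{Z \times \{0\}} (W \times \PP^{1}). \]
Then $g$ induces a morphism $\widetilde{W} \rightarrow \widetilde{T}$ over
$\PP^{1}$. The fiber of $\widetilde{T}$ over $0$ is the union of
$P = \PP(N_{S/T} \oplus \cO)$ and $\Bl_{S} T$. The subvariety
$S \times \PP^{1} \subset \widetilde{T}$ is disjoint from $\Bl_{S}T$. It
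meets $T \times \{1\}$ transversally in $S$, and it meets $P$ transversally
in the zero section. Pull back $N$ to $\widetilde{T}$ and let
$\Theta = [S \times \PP^{1}, e]$. Since $P \rightarrow T$ factors through
$S$, the section $e$ is defined on the whole of $P$. By
equation~(\ref{eqn:transversal}),
\begin{equation} \label{eqn:Theta}
 \Theta|_{T \times \{1\}} = [S,e], \hspace{20pt}
 \Theta|_{\Bl_{S}T} = 0, \hspace{20pt}
 \Theta|_{P} = e \cdot c_{c}(Q),
\end{equation}
where $Q$ is the universal quotient bundle on $P$, whose top Chern class is
the class of the zero section.

The pull-backs of $N$ from $\widetilde{T}$ and of $g^{*}N$ from $W$ coincide
on $\widetilde{W}$. So $\Theta \wedge \eta$ can be integrated over cycles on
$\widetilde{W}$. The fibers of $\widetilde{W}$ over $1$ and $0$ give the
rationally equivalent cycles
\[ [W] \hspace{20pt} {\rm and} \hspace{20pt}
   [\PP(C \oplus \cO)] + [\Bl_{Z} W], \]
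where $\Bl_{Z}W$ is empty if $Z=W$. Moreover $\PP(C \oplus \cO)$ maps to $P$
and $\Bl_{Z}W$ maps to $\Bl_{S}T$. Equation~(\ref{eqn:Theta}) therefore gives
\[ \int_{W} g^{*}[S,e] \wedge \eta
   = \int_{c_{c}(Q) \cap [\PP(C \oplus \cO)]} e\eta. \]
The push-forward of $c_{c}(Q) \cap [\PP(C \oplus \cO)]$ to $Z$ is $i^{!}[W]$
(cf.\ \cite[Proposition 3.3 and Section 6.1]{F}). This proves the lemma.
$\Box$

\medskip
We will apply this lemma to the diagonal $\Delta_{X} \subset X \times X$. The
line bundle $L^{-1} \boxtimes L$ has a canonical section $1$ on $\Delta_{X}$.
Let $\{ v_{j} \}$ be a basis of $H(X,L)$ consisting of classes of pure type,
and let $\{ v^{j} \}$ be the basis of $H(X,L^{-1})$ such that
$\int_{X} v_{j} \wedge v^{k} = \delta_{j}^{k}$. Then
\begin{equation} \label{eqn:diagonal}
 [\Delta_{X}, 1] = \sum_{j} {\rm pr}_{1}^{*} v^{j} \wedge {\rm pr}_{2}^{*} v_{j}.
\end{equation}
In fact, both sides have even parity and both pair with
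${\rm pr}_{1}^{*} a \wedge {\rm pr}_{2}^{*} b$ to give $\int_{X} a \wedge b$,
for all $a \in H(X,L)$ and $b \in H(X,L^{-1})$. So
equation~(\ref{eqn:diagonal}) follows from the K\"unneth formula.

\section{Twisted correspondences}
\label{sec:Corr}

In this section and the next one, each smooth projective variety $X$, $Y$,
$U$ comes with a fixed line bundle $L_{X}$, $L_{Y}$, $L_{U}$. Let
\[ \pi: E(X,Y) \longrightarrow X \times Y \]
be the principal $\C^{*}$-bundle whose points are triples $(x,y,\theta)$,
where $\theta$ is an isomorphism from the fiber of $L_{X}$ at $x$ to the
fiber of $L_{Y}$ at $y$. This is a smooth quasi-projective variety. We write
$s$ and $t$ for the projections to $X$ and $Y$, from either $E(X,Y)$ or
$X \times Y$. We consider $\theta$ as a nowhere vanishing section of
$s^{*}L_{X}^{-1} \otimes t^{*}L_{Y}$ on $E(X,Y)$.

\begin{defi}
{\rm The space of {\it twisted correspondences} of dimension $k$ from $X$ to
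$Y$ is
\[ \Corr_{k}(X,Y) := \varinjlim_{Z} A_{k}(Z), \]
where $Z$ runs over all projective closed subschemes of $E(X,Y)$. We write
$\Corr(X,Y) = \bigoplus_{k} \Corr_{k}(X,Y)$.}
\end{defi}

For example, each $\lambda \in \C^{*}$ gives a projective subvariety
\[ \Delta_{X,\lambda} := \{ (x,x,\lambda \cdot {\rm id}) \mid x \in X \}
   \subset E(X,X). \]
Composition of isomorphisms defines a morphism
\[ \nu: E(X,Y) \times_{Y} E(Y,U) \longrightarrow E(X,U). \]
If $\alpha \in \Corr(X,Y)$ and $\beta \in \Corr(Y,U)$ are represented by
cycles on $Z$ and $Z'$, then $\Delta_{Y}^{!}(\alpha \times \beta)$ is a cycle
class on the projective scheme $Z \times_{Y} Z'$. We define
\[ \beta \circ \alpha := \nu_{*} \, \Delta_{Y}^{!} (\alpha \times \beta)
   \in \Corr(X,U). \]

\begin{defi}
{\rm For $\alpha \in \Corr(X,Y)$ and $m \in \Z$, define a linear map
$\alpha_{m}: H(X,L_{X}^{m}) \rightarrow H(Y,L_{Y}^{m})$ by
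\[ \int_{Y} \alpha_{m}(a) \wedge b = \int_{\alpha} \theta^{m} \, s^{*}a \wedge t^{*}b \]
for all $a \in H(X,L_{X}^{m})$ and $b \in H(Y,L_{Y}^{-m})$.}
\end{defi}

It is immediate from the definition that
\begin{equation} \label{eqn:identity}
 [\Delta_{X,\lambda}]_{m} = \lambda^{m} \cdot {\rm id}.
\end{equation}
If $\alpha$ has dimension $k$, then $\alpha_{m}$ adds $\dim Y - k$ to both
$p$ and $q$. In particular $\alpha_{m}$ preserves $p-q$ and the parity, and
\begin{equation} \label{eqn:commutator}
 \mu_{Y} \, \alpha_{m} - \alpha_{m} \, \mu_{X} = (\dim Y - k) \, \alpha_{m}.
\end{equation}

\begin{lem} \label{lem:composition}
For all $\alpha \in \Corr(X,Y)$, $\beta \in \Corr(Y,U)$ and $m \in \Z$,
\[ (\beta \circ \alpha)_{m} = \beta_{m} \, \alpha_{m}. \]
\end{lem}
{\bf Proof}:
By linearity and resolution of singularities, we may assume that $\alpha$ and
$\beta$ are the push-forwards of the fundamental classes of smooth projective
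varieties $V$ and $V'$. Let $\theta$ and $\theta'$ be the corresponding
tautological sections. Let $g: V \times V' \rightarrow Y \times Y$ be the
product of the two maps to $Y$. Choose bases $\{v_{j}\}$ and $\{v^{j}\}$ as
in equation~(\ref{eqn:diagonal}) for the line bundle $L_{Y}^{m}$. For
$a \in H(X,L_{X}^{m})$ and $b \in H(U,L_{U}^{-m})$, omitting the obvious
pull-backs, we have
\begin{eqnarray*}
 \int_{U} \beta_{m}\alpha_{m}(a) \wedge b
 &=& \sum_{j} \int_{V} \theta^{m} \, a \wedge v^{j} \cdot
              \int_{V'} \theta'^{m} \, v_{j} \wedge b \\
 &=& \int_{V \times V'} g^{*}[\Delta_{Y},1] \wedge
              \left( \theta^{m} \theta'^{m} \, a \wedge b \right) \\
 &=& \int_{\Delta_{Y}^{!}[V \times V']} (\theta' \theta)^{m} \, a \wedge b.
\end{eqnarray*}
The second equality is equation~(\ref{eqn:diagonal}) and the third is
Lemma~\ref{lem:Gysin}. On $V \times_{Y} V'$, the composite $\theta'\theta$ is
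the pull-back by $\nu$ of the tautological section on $E(X,U)$. Refined Gysin
maps commute with proper push-forward. Hence the last integral is
$\int_{U} (\beta \circ \alpha)_{m}(a) \wedge b$.
$\Box$

\medskip
The dimension of $H(X,L_{X}^{m})$ may grow like $|m|^{n}$. The following
Lefschetz formula shows that nevertheless no power of $m$ occurs in the
supertrace of a twisted correspondence.

\begin{thm} \label{thm:trace}
For every $\alpha \in \Corr(X,X)$, there are finitely many numbers
$r_{l} \in \Q$ and $\lambda_{l} \in \C^{*}$ such that
\[ \str (\alpha_{m}) = \sum_{l} r_{l} \, \lambda_{l}^{m} \]
for all $m \in \Z$.
\end{thm}
{\bf Proof}:
A component of $\alpha$ of dimension different from $n = \dim X$ changes the
type of every class, so its supertrace is zero. We may therefore assume that
$\alpha$ is the push-forward of the fundamental class of a smooth projective
variety $V$ of dimension $n$. Let $g = (t,s): V \rightarrow X \times X$.
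Choose bases $\{v_{j}\}$ and $\{v^{j}\}$ as in
equation~(\ref{eqn:diagonal}) for $L_{X}^{m}$. Since $v_{j}$ and $v^{j}$ have
the same parity,
\begin{eqnarray*}
 \str(\alpha_{m})
 &=& \sum_{j} (-1)^{|v_{j}|} \int_{V} \theta^{m} \, s^{*}v_{j} \wedge t^{*}v^{j}
 \;=\; \sum_{j} \int_{V} \theta^{m} \, t^{*}v^{j} \wedge s^{*}v_{j} \\
 &=& \int_{V} g^{*}[\Delta_{X},1] \cdot \theta^{m}
 \;=\; \int_{\Delta_{X}^{!}[V]} \theta^{m},
\end{eqnarray*}
by Lemma~\ref{lem:Gysin}. Represent $\Delta_{X}^{!}[V]$ by a zero-cycle
$\sum_{l} r_{l} [z_{l}]$ on $g^{-1}(\Delta_{X})$. This cycle does not depend
on $m$. The image of $z_{l}$ in $E(X,X)$ has the form
$(x_{l}, x_{l}, \lambda_{l} \cdot {\rm id})$, and the last integral is
$\sum_{l} r_{l} \lambda_{l}^{m}$.
$\Box$

\begin{cor} \label{cor:criterion}
Let $\dim X = \dim Y = n$. Suppose that $\alpha \in \Corr(X,Y)$ and
$\beta \in \Corr(Y,X)$ satisfy
\[ \beta \circ \alpha = [\Delta_{X,\lambda}], \hspace{30pt}
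   \alpha \circ \beta = [\Delta_{Y,\lambda'}] \]
for some $\lambda, \lambda' \in \C^{*}$. Then every $\alpha_{m}$ is an
isomorphism, and
\[ \int_{X} c_{1}(L_{X}) \, c_{n-1}(X) = \int_{Y} c_{1}(L_{Y}) \, c_{n-1}(Y). \]
\end{cor}
{\bf Proof}:
By Lemma~\ref{lem:composition} and equation~(\ref{eqn:identity}), both
$\beta_{m}\alpha_{m}$ and $\alpha_{m}\beta_{m}$ are non-zero multiples of the
identity. So $\alpha_{m}$ is invertible and
$\alpha_{m}^{-1} = \lambda^{-m} \beta_{m}$. Let $\alpha^{(k)}$ be the
component of $\alpha$ of dimension $k$ and define
\[ \dot{\alpha} := \sum_{k} (n-k) \, \alpha^{(k)} \in \Corr(X,Y). \]
By equation~(\ref{eqn:commutator}),
$\mu_{Y}\alpha_{m} - \alpha_{m}\mu_{X} = \dot{\alpha}_{m}$. Hence
\[ \alpha_{m}^{-1} \mu_{Y} \alpha_{m} - \mu_{X}
   = \lambda^{-m} \, (\beta \circ \dot{\alpha})_{m}. \]
Take supertraces of both sides. Since $\alpha_{m}$ preserves the parity,
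Lemma~\ref{lem:mu} and Theorem~\ref{thm:trace} give
\begin{equation} \label{eqn:linear}
 A + B m = \sum_{l} r_{l} \, (\lambda_{l}/\lambda)^{m}
 \hspace{20pt} \mbox{for all } m \in \Z,
\end{equation}
where $A$ is a constant and
\[ B = \int_{X} c_{1}(L_{X}) \, c_{n-1}(X) - \int_{Y} c_{1}(L_{Y}) \, c_{n-1}(Y). \]
Let $\rho_{1}, \ldots, \rho_{d}$ be the distinct values of
$\lambda_{l}/\lambda$ which are different from $1$. Let $\sigma$ be the shift
$m \mapsto m+1$ acting on functions of $m$. The operator
$(\sigma - 1) \prod_{i} (\sigma - \rho_{i})$ annihilates the right hand side
of equation~(\ref{eqn:linear}), and it sends the left hand side to
$B \prod_{i} (1 - \rho_{i})$. Therefore $B=0$.
$\Box$

\medskip
{\bf Remark}: If $\alpha$ has pure dimension $n$, then $\dot{\alpha} = 0$ and
Theorem~\ref{thm:trace} is not needed. The correspondences which come from
derived equivalences usually have components of several dimensions.

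\section{Lifting Fourier-Mukai kernels}
\label{sec:FM}

We write $D^{b}$ for the bounded derived category of coherent sheaves. All
functors in this section are derived. For kernels
$\cP \in D^{b}(X \times Y)$ and $\cQ \in D^{b}(Y \times U)$, their usual
convolution is denoted by $\cQ \circ \cP \in D^{b}(X \times U)$.

Let $D^{b}_{c}(E(X,Y))$ be the category of objects of $D^{b}(E(X,Y))$ whose
support is projective. The map $E(X,Y) \times E(Y,U) \rightarrow Y \times Y$
is smooth. So the inclusion
\[ \iota: E(X,Y) \times_{Y} E(Y,U) \longrightarrow E(X,Y) \times E(Y,U) \]
is a closed embedding of smooth varieties, its normal bundle is the pull-back
of the tangent bundle of $Y$, and $\iota^{!} = \Delta_{Y}^{!}$. For
$\cF \in D^{b}_{c}(E(X,Y))$ and $\cG \in D^{b}_{c}(E(Y,U))$, define
\[ \cG \circ \cF := \nu_{*} \, \iota^{*} (\cF \boxtimes \cG). \]
This belongs to $D^{b}_{c}(E(X,U))$ because
$\iota^{*}(\cF \boxtimes \cG)$ has projective support. Since $\pi$ is flat
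and affine, base change along $\Delta_{Y}$ gives
\begin{equation} \label{eqn:convolution}
 \pi_{*}(\cG \circ \cF) \cong (\pi_{*}\cG) \circ (\pi_{*}\cF).
\end{equation}

\begin{lem} \label{lem:lift}
Let $\cP \in D^{b}(X \times Y)$ satisfy
$\cP \otimes s^{*}L_{X} \cong \cP \otimes t^{*}L_{Y}$. Then there exists
$\cF \in D^{b}_{c}(E(X,Y))$ such that $\pi_{*}\cF \cong \cP$.
\end{lem}
{\bf Proof}:
Let $M = s^{*}L_{X}^{-1} \otimes t^{*}L_{Y}$ on $X \times Y$, and choose an
isomorphism $\varphi: \cP \rightarrow \cP \otimes M$. Since $\theta$
trivializes $\pi^{*}M$, we obtain an automorphism
$u = \theta^{-1} \pi^{*}\varphi$ of $\pi^{*}\cP$. Let $\cF$ be a cone of
\[ 1 - u: \pi^{*}\cP \longrightarrow \pi^{*}\cP. \]
We have $\pi_{*}\pi^{*}\cP = \bigoplus_{j \in \Z} \cP \otimes M^{j}$, and $u$
maps the $j$-th summand isomorphically onto the $(j+1)$-th summand. Using the
powers of $u$, we can identify this object with
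$\cP \otimes_{\C} \C[z,z^{-1}]$ in such a way that $u$ is the multiplication
by $z$. The multiplication by $1-z$ on $\C[z,z^{-1}]$ is injective with
cokernel $\C$. Hence $\pi_{*}\cF \cong \cP$.

It remains to check the support. Let ${\cal H}$ be a cohomology sheaf of
$\cF$, and $Z$ its scheme-theoretic support. Since $\pi$ is affine,
$\pi_{*}{\cal H}$ is a cohomology sheaf of $\cP$, so it is coherent. The sheaf
$\pi_{*}\cO_{Z}$ embeds in ${\cal E}nd(\pi_{*}{\cal H})$, so it is also
coherent. Thus $Z$ is finite over $X \times Y$ and therefore projective.
$\Box$

\begin{lem} \label{lem:liftdiag}
If $\cF \in D^{b}_{c}(E(X,X))$ and $\pi_{*}\cF \cong \cO_{\Delta_{X}}$, then
$\cF \cong \cO_{\Delta_{X,\lambda}}$ for some $\lambda \in \C^{*}$.
\end{lem}
{\bf Proof}:
Since $\pi$ is affine, $\cF$ is a sheaf. It is determined by a module
structure on $\cO_{\Delta_{X}}$ over $\pi_{*}\cO_{E(X,X)}$, that is, by a
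homomorphism of $\cO_{X \times X}$-algebras
\[ \pi_{*}\cO_{E(X,X)} \longrightarrow {\cal E}nd(\cO_{\Delta_{X}}) = \cO_{\Delta_{X}}. \]
So $\cF$ is the structure sheaf of a section of
$\pi^{-1}(\Delta_{X}) = X \times \C^{*}$ over $X$. Such a section is constant
because $X$ is a projective variety.
$\Box$

\medskip
To pass from complexes to cycles, we use the Riemann-Roch transformation of
Baum, Fulton and MacPherson (cf.\ \cite[Chapter 18]{F}). Let $\cF$ be a
bounded complex of coherent sheaves on a smooth quasi-projective variety $E$,
whose cohomology sheaves are sheaves on a projective subscheme $Z$. Define
\[ \tau(\cF) := \sum_{j} (-1)^{j} \tau_{Z}({\cal H}^{j}(\cF))
   = \td(E) \cdot \ch_{Z}^{E}(\cF) \cap [E] \; \in A_{*}(Z), \]
where $\ch_{Z}^{E}$ is the localized Chern character. The first expression
shows that $\tau$ commutes with push-forward and with exterior products. The
localized Chern character commutes with Gysin maps. So the second expression
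shows that, for a closed embedding $\iota: E' \rightarrow E$ of smooth
varieties,
\begin{equation} \label{eqn:tauGysin}
 \tau(\iota^{*}\cF) = \td(N_{E'/E})^{-1} \cap \iota^{!}\tau(\cF)
 \hspace{20pt} \mbox{in } A_{*}(Z \cap E').
\end{equation}

\begin{defi}
{\rm For $\cF \in D^{b}_{c}(E(X,Y))$, define}
\[ \gamma(\cF) := s^{*}\td(X)^{-1} \cap \tau(\cF) \in \Corr(X,Y). \]
\end{defi}

\begin{lem} \label{lem:gamma}
For all $\cF \in D^{b}_{c}(E(X,Y))$, $\cG \in D^{b}_{c}(E(Y,U))$ and
$\lambda \in \C^{*}$,
\[ \gamma(\cG \circ \cF) = \gamma(\cG) \circ \gamma(\cF), \hspace{30pt}
   \gamma(\cO_{\Delta_{X,\lambda}}) = [\Delta_{X,\lambda}]. \]
\end{lem}
{\bf Proof}:
By equation~(\ref{eqn:tauGysin}),
\[ \tau(\cG \circ \cF) = \nu_{*} \left( \td(Y)^{-1} \cap
    \Delta_{Y}^{!} (\tau(\cF) \times \tau(\cG)) \right)
   = \gamma(\cG) \circ \tau(\cF). \]
Multiplying by $s^{*}\td(X)^{-1}$ and using the projection formula, we obtain
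the first formula. The second one holds because
$\Delta_{X,\lambda} \cong X$ and $\tau_{X}(\cO_{X}) = \td(X) \cap [X]$.
$\Box$

\section{Applications to derived equivalences}
\label{sec:App}

\subsection{Chern numbers}

By an equivalence we mean a $\C$-linear exact equivalence. We recall two
standard facts. First, every equivalence
$\Phi: D^{b}(X) \rightarrow D^{b}(Y)$ between smooth projective varieties has
the form $t_{*}(\cP \otimes s^{*}(\cdot))$ for a kernel
$\cP \in D^{b}(X \times Y)$ which is unique up to isomorphism. This is a
theorem of Orlov (cf.\ \cite{O1} and \cite[Theorem 5.14]{H}). Composition of
functors corresponds to convolution of kernels. Second, $\dim X = \dim Y$ and
$\Phi$ commutes with the Serre functors (cf.\
\cite[Lemma 1.30 and Proposition 4.1]{H}). Hence
\begin{equation} \label{eqn:Serre}
 \Phi(\omega_{X} \otimes \cdot) \cong \omega_{Y} \otimes \Phi(\cdot).
\end{equation}

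\begin{thm} \label{thm:L}
Let $X$ and $Y$ be smooth complex projective varieties of dimension $n$ with
line bundles $L_{X}$ and $L_{Y}$. If there is an equivalence
$\Phi: D^{b}(X) \rightarrow D^{b}(Y)$ such that the functors
$\Phi(L_{X} \otimes \cdot)$ and $L_{Y} \otimes \Phi(\cdot)$ are isomorphic,
then
\[ \int_{X} c_{1}(L_{X}) \, c_{n-1}(X) = \int_{Y} c_{1}(L_{Y}) \, c_{n-1}(Y). \]
\end{thm}
{\bf Proof}:
Let $\cP$ and $\cQ$ be the kernels of $\Phi$ and $\Phi^{-1}$. The functor
$\Phi^{-1}$ also intertwines the two line bundles. By the uniqueness of
kernels, $\cP$ and $\cQ$ both satisfy the assumption of
Lemma~\ref{lem:lift}, and
\[ \cQ \circ \cP \cong \cO_{\Delta_{X}}, \hspace{30pt}
   \cP \circ \cQ \cong \cO_{\Delta_{Y}}. \]
Choose $\cF \in D^{b}_{c}(E(X,Y))$ and $\cG \in D^{b}_{c}(E(Y,X))$ with
$\pi_{*}\cF \cong \cP$ and $\pi_{*}\cG \cong \cQ$. By
equation~(\ref{eqn:convolution}) and Lemma~\ref{lem:liftdiag},
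\[ \cG \circ \cF \cong \cO_{\Delta_{X,\lambda}}, \hspace{30pt}
   \cF \circ \cG \cong \cO_{\Delta_{Y,\lambda'}} \]
for some $\lambda, \lambda' \in \C^{*}$. By Lemma~\ref{lem:gamma}, the twisted
correspondences $\alpha = \gamma(\cF)$ and $\beta = \gamma(\cG)$ satisfy the
assumptions of Corollary~\ref{cor:criterion}. The theorem follows.
$\Box$

\begin{thm} \label{thm:main}
If $X$ and $Y$ are derived equivalent smooth complex projective varieties of
dimension $n$, then
\[ \int_{X} c_{1}(X) \, c_{n-1}(X) = \int_{Y} c_{1}(Y) \, c_{n-1}(Y). \]
\end{thm}
{\bf Proof}:
By equation~(\ref{eqn:Serre}), Theorem~\ref{thm:L} applies to
$L_{X} = \omega_{X}$ and $L_{Y} = \omega_{Y}$.
$\Box$

\subsection{Hodge numbers and Betti numbers}

In this subsection $X$ and $Y$ are derived equivalent smooth complex
projective varieties of dimension $n$. The isomorphism $\alpha_{0}$ from the
proof of Theorem~\ref{thm:L} preserves $p-q$. This recovers the well known
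equalities
\begin{equation} \label{eqn:HH}
 \sum_{p-q=k} h^{p,q}(X) = \sum_{p-q=k} h^{p,q}(Y)
\end{equation}
for all $k$.

\begin{cor} \label{cor:moments}
For every polynomial $f(p,q)$ of degree at most three,
\[ \sum_{p,q} (-1)^{p+q} f(p,q) \, h^{p,q}(X)
   = \sum_{p,q} (-1)^{p+q} f(p,q) \, h^{p,q}(Y). \]
In particular,
\[ \sum_{i} (-1)^{i} \, i^{2} \, b_{i}(X) = \sum_{i} (-1)^{i} \, i^{2} \, b_{i}(Y). \]
\end{cor}
{\bf Proof}:
Write $f$ as a polynomial in $a = p - \frac{n}{2}$ and
$b = q - \frac{n}{2}$. By Serre duality, a monomial of odd degree in $a$ and
$b$ contributes zero to both sides. So it suffices to consider $f=1$,
$(a-b)^{2}$, $a^{2}$ and $b^{2}$. The first two cases follow from
equation~(\ref{eqn:HH}). In particular $X$ and $Y$ have the same Euler
characteristic. The case $f=a^{2}$ then follows from
equation~(\ref{eqn:LW}) and Theorem~\ref{thm:main}, and the case $f=b^{2}$
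follows by Hodge symmetry. The last formula is the case $f=(p+q)^{2}$.
$\Box$

\medskip
For the next application we also need the following consequence of the
invariance of the Mukai pairing.

\begin{lem} \label{lem:signature}
If $n$ is even, then $X$ and $Y$ have the same signature.
\end{lem}
{\bf Proof}:
For $v = \sum_{j} v_{j}$ with $v_{j} \in H^{2j}(X;\Q)$, let
$v^{\vee} = \sum_{j} (-1)^{j} v_{j}$. An equivalence induces an isomorphism
of even rational cohomology which preserves the Mukai pairing
$\int e^{c_{1}/2} \, v^{\vee} w$ (cf.\ \cite[Proposition 5.44]{H}). By
equation~(\ref{eqn:Serre}), this isomorphism intertwines the multiplications
by $e^{-c_{1}}$, and hence their unipotent square roots $e^{-c_{1}/2}$. So it
preserves the form $\int v^{\vee} w$. For even $n$ this form is symmetric,
and its signature is $(-1)^{n/2}$ times the signature of the variety.
$\Box$

\begin{cor} \label{cor:six}
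Assume that $n \leq 6$ and $h^{p,q}(X) = h^{p,q}(Y)$ for all $p \neq q$. Then
$X$ and $Y$ have the same Hodge numbers. In particular, this conclusion holds
if $n \leq 6$ and $h^{p,q}(X) = 0$ for all $p \neq q$.
\end{cor}
{\bf Proof}:
Let $d_{p} = h^{p,p}(X) - h^{p,p}(Y)$. Then $d_{0} = 0$ and
$d_{p} = d_{n-p}$. By Corollary~\ref{cor:moments},
\[ \sum_{p} d_{p} = 0, \hspace{30pt}
   \sum_{p} \left( p - \frac{n}{2} \right)^{2} d_{p} = 0. \]
For $n \leq 3$ the first equation suffices. For $n=4$ these equations are
$2d_{1} + d_{2} = 0$ and $d_{1} = 0$. For $n=5$ they are $d_{1} + d_{2} = 0$
and $9d_{1} + d_{2} = 0$. For $n=6$ they are
\[ 2d_{1} + 2d_{2} + d_{3} = 0, \hspace{30pt} 4d_{1} + d_{2} = 0. \]
By the Hodge index theorem, the signature is $\sum_{p,q} (-1)^{q} h^{p,q}$.
So for $n=6$, Lemma~\ref{lem:signature} gives the third equation
$-2d_{1} + 2d_{2} - d_{3} = 0$. In each case all $d_{p}$ vanish. The last
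statement follows since, by equation~(\ref{eqn:HH}), the vanishing of
$h^{p,q}(X)$ for all $p \neq q$ implies the same for $Y$.
$\Box$

\end{document}
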